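\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\G}{\mathbb G}
\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}\newcommand{\cK}{\mathcal K}
\newcommand{\ep}{\varepsilon}\newcommand{\ph}{\varphi}
\newcommand{\sm}{\setminus}\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tan}{Tan}\DeclareMathOperator{\tr}{tr}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Density one and rectifiability for arbitrary norms]{Density one characterizes rectifiability in codimension one for every norm}
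\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a set of finite $k$-dimensional Hausdorff measure in a normed space of dimension $k+1$ is $k$-rectifiable if and only if its density equals one almost everywhere. No smoothness or strict convexity of the norm is assumed, and the Hausdorff measure may be replaced by the spherical measure. In particular, Marstrand's theorem on two dimensional sets in $\R^3$ holds for every norm. We also give an application to homogeneous groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A subset of a metric space is $k$-rectifiable if countably many Lipschitz images of subsets of $\R^k$ cover it up to an $\cH^k$-null set. Idu, Magnani and Maiale \cite{IMM} characterized these sets in all homogeneous groups, by means of tangent measures and approximate tangent groups. Such criteria are insensitive to the shape of the metric balls. The classical criterion based on the {\em density}
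\[
\Theta^k(\mu,x)=\lim_{r\to0}\frac{\mu(B(x,r))}{r^k}
\]
is of a different nature, and it is not understood even in groups of step one, which are the finite dimensional normed spaces.

We normalize the Hausdorff measure $\cH^k$ and the spherical measure $\cS^k$ with the gauge $(\diam/2)^k$. By the theorems of Besicovitch \cite{Bes}, Marstrand \cite{Mar} and Mattila \cite{Mat}, a set $E$ of finite $\cH^k$ measure in Euclidean space is $k$-rectifiable exactly when $\Theta^k(\cH^k\res E,\cdot)=1$ almost everywhere on $E$. Preiss \cite{Pre} proved that the existence of the density already suffices. Kirchheim \cite{Kir} showed that rectifiable sets have density one in every metric space, and the converse became known as the Hausdorff density conjecture. It is true for $k=1$, by Preiss and Ti\v ser \cite{PT}. For $k\ge2$, Bate \cite{Bate} has recently given a counterexample, built from a subset of the infinite dimensional space $\ell_1$.

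In finite dimensions, Wilson \cite{Wil} proved the conjecture for strictly convex norms. Julia and Merlo \cite{JM} proved it in homogeneous groups with a smooth-box distance, by reduction to the Euclidean first layer. Both results go back to Marstrand's observation that a set of density one is almost symmetric about its points. This fails as soon as the unit sphere contains a segment. For example, the graph of any $1$-Lipschitz function on $\ell_\infty^k$ is an isometric copy of $\ell_\infty^k$ in $\ell_\infty^{k+1}$. For norms with flat faces the known results are those of Lorent: locally $2$-uniform measures in $\ell_\infty^3$ are rectifiable \cite{Lor03}, and for polyhedral norms a positive and finite $s$-density with $s\le2$ forces $s$ to be an integer \cite{Lor07}.

We settle the conjecture in codimension one, for all norms.

\begin{The}\label{t:main}
Let $X$ be a real normed space of dimension $k+1$, with $k\ge1$. Let $E\subset X$ be a Borel set with $\cH^k(E)<\infty$. The following conditions are equivalent.
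\begin{enumerate}[label=(\roman*),itemsep=.3em]
\item The set $E$ is $k$-rectifiable.
\item $\Theta^k(\cH^k\res E,x)=1$ for $\cH^k$-a.e.\ $x\in E$.
\item $\Theta^k(\cS^k\res E,x)=1$ for $\cH^k$-a.e.\ $x\in E$.
\end{enumerate}
\end{The}

Together with \cite{PT}, this gives the density characterization of $k$-rectifiability in all three dimensional normed spaces and for all $k$. Our method uses the codimension in an essential way, and we do not settle the range $2\le k\le\dim X-2$.

The theorem passes to homogeneous groups by the idea of \cite{JM}. Let $\G=H^1\oplus\dots\oplus H^\iota$ have a homogeneous norm $\|\cdot\|$, and let $\pi$ be the projection onto $H^1$. We consider the condition
\begin{equation}\label{e:box}
\|xy\|<2\quad\text{whenever}\quad \|x\|\le1,\quad \|y\|\le1,\quad \|\pi x\|<1.
\end{equation}
It holds for the box norms $\max\{\|x_1\|_0,\ep_2|x_2|^{1/2},\dots,\ep_\iota|x_\iota|^{1/\iota}\}$, where $\|\cdot\|_0$ is any norm on $H^1$ and each $\ep_j$ is small in terms of the previous ones.

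\begin{Cor}\label{c:groups}
Assume \eqref{e:box} and $\dim H^1=k+1$. A Borel set $E\subset\G$ with $\cH^k(E)<\infty$ is $k$-rectifiable if and only if $\Theta^k(\cH^k\res E,x)=1$ for $\cH^k$-a.e.\ $x\in E$.
\end{Cor}

The content of Theorem~\ref{t:main} is the implication from (iii) to (i). We do not classify the tangent measures. Instead we look for a single tangent hyperplane $V$ from which a set of density one cannot depart without gaining mass. A purely unrectifiable set has to depart from $V$ almost everywhere, and the total gain contradicts the density assumption. This is Theorem~\ref{t:nostable}. The difficulty is that the set could save mass by opening holes at a very small scale.

The hyperplane is found in two stages. If the norm has a corner along a positive portion of $V$, the gain is of first order and dominates the effect of the holes. Hence no such hyperplane is tangent. From this we deduce that every tangent measure is the weight of a varifold that is stationary for the Busemann area. We then choose an extremal tangent hyperplane and use stationarity to show that the holes are negligible compared with the tilt.

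The last step follows the scheme of Allard's Lipschitz approximation \cite{All}; see \cite{DFT} for recent regularity results on anisotropic varifolds. Our integrand, however, is merely convex, with no ellipticity and no bound on its second derivatives. To handle it we use a Lipschitz truncation whose constant does not depend on the convex set constraining the gradient (Lemma~\ref{l:trunc}).

Section~\ref{s:basic} fixes the notation and introduces the Busemann area. Section~\ref{s:tech} contains the facts on tangent measures and the truncation lemma. The mass estimate on purely unrectifiable sets is proved in Section~\ref{s:mass}, the hyperplane is found in Section~\ref{s:stable}, and Section~\ref{s:main} concludes the proofs.

\section{Basic facts on normed spaces}\label{s:basic}

\subsection{Hyperplanes and ridges}
We fix a normed space $(X,\|\cdot\|)$ of dimension $k+1$. Balls $B(x,r)$ are closed, and $|\cdot|$ denotes auxiliary Euclidean norms. A hyperplane $T$ is a $k$-dimensional linear subspace. The measure $\nu_T=\cH^k\res T$ is the Haar measure of $T$ with $\nu_T(B(0,1))=1$, see \cite{Kir}.

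Let $\Sigma$ be the cone of points where the norm is not differentiable. It is covered by countably many Lipschitz hypersurfaces \cite{Zaj}, hence by countably many $C^1$ hypersurfaces and an $\cH^k$-null set.

\begin{Def}
A hyperplane $T$ is a {\em ridge} if $\cH^k(T\cap\Sigma)>0$.
\end{Def}

We fix an odd Borel selection $\ell(y)\in X^*$ of the subdifferential of the norm. It is continuous at the points of $X\sm\Sigma$, and $\ell(y)(y)=\|y\|$. We also fix a smooth nonincreasing function $\ph$ on $\R$, constant on $(-\infty,1/2]$ and zero on $[1,\infty)$, with $\int_0^1\ph(t)\,d(t^k)=1$. We set
\[
K(y)=\ph(\|y\|),\qquad K_r(y)=r^{-k}K(y/r),\qquad dK(y)=\ph'(\|y\|)\,\ell(y).
\]
To a Radon measure $\nu$ we associate the endomorphism $M(\nu)$ of $X$ given by
\[
M(\nu)w=-\int dK(y)(w)\,y\,d\nu(y).
\]

\subsection{The Busemann area}
For $\xi\in X^*\sm\{0\}$ let $\lambda_\xi=\delta(\xi(y))\,dy$ be the Haar measure on $\ker\xi$ obtained by disintegrating a fixed Lebesgue measure with respect to $\xi$. We put
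\[
\cA(\xi)=\lambda_\xi(B(0,1))^{-1},\qquad\text{so that}\qquad \nu_{\ker\xi}=\cA(\xi)\lambda_\xi .
\]
Busemann's theorem \cite{Bus} states that $\cA$ is a norm on $X^*$. We call $\xi$ a {\em unit normal} of $T$ if $\ker\xi=T$ and $\cA(\xi)=1$. If $\cA$ is differentiable at such a $\xi$, its gradient $n(\xi)\in X$ satisfies
\begin{equation}\label{e:n}
\xi(n(\xi))=1,\qquad |\xi'(n(\xi))|\le\cA(\xi')\quad\text{for all }\xi'\in X^*.
\end{equation}

\begin{Lem}\label{l:P}
Let $T$ be a hyperplane that is not a ridge, with unit normal $\xi$. Then $\cA$ is differentiable at $\xi$, the map $M$ is weakly continuous at $\nu_T$, and $M(\nu_T)$ is the projection
\[
P_Tw=w-\xi(w)\,n(\xi).
\]
\end{Lem}

\begin{proof}
Continuity holds because $dK$ is continuous $\nu_T$-a.e. The range of $M(\nu_T)$ lies in $T$, and integration by parts shows that it is the identity on $T$. Thus $M(\nu_T)w=w-\xi(w)n$ for some $n\in X$. For an endomorphism $L$ and small $s$,
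\[
\frac1{\cA(\xi\circ(I+sL))}=\frac1{\det(I+sL)}\int K\big((I+sL)^{-1}y\big)\,d\nu_T(y).
\]
By dominated convergence, the derivative at $s=0$ is $-\tr L+\tr(LM(\nu_T))=-\xi(Ln)$. Every covector has the form $\xi\circ L$, so the convex function $\cA$ has gradient $n$ at $\xi$.
\end{proof}

A {\em splitting} consists of a hyperplane $V$, a unit normal $h$ of $V$ and a vector $e$ with $h(e)=1$. Given a splitting, we write
\[
\Pi y=y-h(y)e,\qquad D(p,r)=V\cap B(p,r),\qquad Z(p,r)=\Pi^{-1}(D(p,r))
\]
for $p\in V$, and $D_r$, $Z_r$ when $p=0$. Integrals and convolutions on $V$ refer to $\cH^k$. If $\xi(e)\ne0$ then $\Pi_\#\lambda_\xi=\lambda_h/|\xi(e)|$. Hence, for any hyperplane $T$ with unit normal $\xi$,
\begin{equation}\label{e:jac}
\cH^k(\Pi(S))=|\xi(e)|\,\cH^k(S)\qquad\text{for Borel sets }S\subset T.
\end{equation}

\section{Technical preliminaries}\label{s:tech}

\subsection{Tangent measures}\label{s:tangent}
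Until the end of Section~\ref{s:stable} we assume, aiming at a contradiction, that
\begin{equation}\label{e:standing}
E\ \text{is purely $k$-unrectifiable, satisfies (iii), and}\ 0<\cS^k(E)<\infty.
\end{equation}
We put $\mu=\cS^k\res E$. For any measure $\nu$ we write $\nu_{x,r}(S)=r^{-k}\nu(x+rS)$. Convergence of measures is weak convergence, for which we fix a metric. The support of a measure called $\nu$ is always denoted by $Y$.

\begin{Lem}\label{l:tan}
There are a compact set $F\subset E$, a $\mu$-density point $x_0\in F$ of $F$, and a compact family $\cT$ of Radon measures with the following properties.
\begin{enumerate}[label=(T\arabic*)]
\item $r^{-k}\mu(B(x,r))\to1$ uniformly on $F$, and $\cT$ is the set of limit points of $\mu_{x_0,r}$ as $r\to0$.
\item If $x_j\in F$, $x_j\to x_0$ and $r_j\to0$, then a subsequence of $\mu_{x_j,r_j}$ converges to an element of $\cT$.
\item If $\nu\in\cT$, then $0\in Y$ and $\nu(B(z,r))\le r^k$ for all $z\in X$ and $r>0$, with equality when $z\in Y$.
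\item If $\nu\in\cT$, $y\in Y$ and $r>0$, then $\nu_{y,r}\in\cT$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \cite[2.10.18(3)]{Fed}, for $\mu$-a.e.\ $x$,
\[
\limsup_{r\to0}\ \sup\{r^{-k}\mu(B(z,r)):x\in B(z,r)\}\le1.
\]
Where the density exists, the set $\Tan(x)$ of limit points of $\mu_{x,r}$ is compact and nonempty. It is a Borel function of $x$ for the Hausdorff distance, and $\dist(\mu_{x,r},\Tan(x))\to0$. The theorems of Egorov and Lusin give a compact $F\subset E$ of positive measure on which this limit, the upper bound above and (iii) hold uniformly, and on which $\Tan$ is continuous. Take a density point $x_0$ of $F$ and let $\cT=\Tan(x_0)$. Then (T1) and (T2) hold. If $\mu_{x_0,r_j}\to\nu$, every $y\in Y$ is a limit of points $(x_j-x_0)/r_j$ with $x_j\in F$. This gives (T3), and (T4) follows from (T2).
\end{proof}

By (T3), each $\nu\in\cT$ is comparable to $\cH^k\res Y$, and convergence in $\cT$ implies local Hausdorff convergence of the supports. Moreover
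\begin{equation}\label{e:max}
\int K_r(y-z)\,d\nu(y)\le1\quad\text{for all }z\in X,\quad\text{with equality for }z\in Y.
\end{equation}
We denote by $\cV$ the compact set of hyperplanes $T$ with $\nu_T\in\cT$.

\begin{Lem}\label{l:flat}
Let $\nu\in\cT$, let $T$ be a hyperplane and let $U$ be an open ball centered at $0$. Suppose that, in $U$, either $\nu$ is concentrated on $T$ or its derivatives in the directions of $T$ vanish. Then $\nu=\nu_T$ in $U$.
\end{Lem}

\begin{proof}
In the first case (T3) gives $\nu\le\nu_T$ in $U$. In the second case $\nu$ is, in $U$, the product of $\nu_T$ and a measure on a transversal line. Letting $r\to0$ in $\nu(B(0,r))=r^k$ shows that this measure has an atom of mass one at $0$, so $\nu\ge\nu_T$ in $U$. In both cases we conclude from $\nu(U)=\nu_T(U)$.
\end{proof}

\subsection{Almost flat measures}
Fix a splitting. By Lemma~\ref{l:flat} and compactness, there is $\eta_*\in(0,1]$ such that, for $\nu\in\cT$,
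\begin{equation}\label{e:eta*}
|h(y)|\le\eta_*\max\{\|\Pi y\|,2\}\ \text{ on }Y\quad\Longrightarrow\quad\dist(\cdot,\Pi(Y))<1/2\ \text{ on }D_1.
\end{equation}

\begin{Def}
Let $0<\eta\le\eta_*$ and $J\ge10$. A measure $\nu\in\cT$ is {\em $(\eta,J)$-flat} if
\[
|h(y-x)|\le\eta\max\{\|\Pi(y-x)\|,2\}\qquad\text{for all }x\in Y\cap Z_{10J},\ y\in Y.
\]
It is {\em tilted} if, in addition, $|h(y-x)|\ge\eta/8$ for some $x,y\in Y\cap Z_5$.
\end{Def}

If $\nu$ is $(\eta,J)$-flat, then $\Pi$ is proper on $Y$ and
\begin{equation}\label{e:dense}
\dist(p,\Pi(Y))\le\eta/\eta_*\qquad\text{for all }p\in D_{5J}.
\end{equation}
Indeed, the distance $s$ is attained at some $x\in Y\cap Z_{10J}$. If $s>\eta/\eta_*$, then $\nu_{x,s}$ contradicts \eqref{e:eta*}.

\subsection{Truncation with a convex constraint}
The next lemma is a scalar relative of the Lipschitz truncations of Acerbi and Fusco \cite{AF} and of M\"uller \cite{Mul}. The set $\cK$ may be very eccentric and far from symmetric, so we use optimal transport in place of maximal functions.

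We need the following form of McCann's interpolation estimate \cite{McC}. Let $c$ be smooth and uniformly convex, and let $s_-,s_+$ be compactly supported densities on $\R^k$, bounded by $1$ and of equal mass. Then the optimal plan for the cost $c(p-q)$ is induced by a map $\mathbf t$, and the image of $s_-$ under $(1-t)I+t\mathbf t$ has density at most $1$ for all $t\in[0,1]$. The reason is that these maps are essentially injective and the approximate differential $D\mathbf t$ has nonnegative eigenvalues, so that $\det((1-t)I+tD\mathbf t)\ge(\det D\mathbf t)^t$. See \cite{GM} and \cite[Sections 6.2 and 9.3]{AGS}.

\begin{Lem}\label{l:trunc}
Let $\Omega\subset\R^k$ be a convex body and let $g:\Omega\to\R$ be Lipschitz. Let $\cK$ be a compact convex neighborhood of $0$ in $(\R^k)^*$, and let $\Psi$ be a convex function with $\Psi\ge\lambda>0$ outside the interior of $\cK$. There is a Lipschitz function $\tilde g$ on $\Omega$ with $d\tilde g\in\cK$ a.e.\ and
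\[
\lambda\,\mathcal L^k(\{g\ne\tilde g\})\le4\int_\Omega\big(\Psi(dg)-\lambda/2\big)_+ .
\]
\end{Lem}

\begin{proof}
Let $c$ be the support function of $\cK$. The convex set $\mathcal U$ of Lipschitz functions with $du\in\cK$ a.e.\ is described by the inequalities $u(p)-u(q)\le c(p-q)$. Let $\tilde g$ minimize $\int|g-u|$ over $\mathcal U$. By minimality there is a function $s$, with $|s|\le1$ and $s=\operatorname{sign}(g-\tilde g)$ on $\{g\ne\tilde g\}$, such that $\tilde g$ maximizes $\int su$ over $\mathcal U$. Adding constants shows that the positive and negative parts $s_\pm$ have the same mass $m$. Clearly $\mathcal L^k(\{g\ne\tilde g\})\le2m$.

Approximating $c$ by smooth uniformly convex functions, we find an optimal plan $\mathbf p$ from $s_-$ to $s_+$, for the cost $c(p-q)$, whose images under $(q,p)\mapsto q+t(p-q)$ have densities $\varrho_t\le1$. By Kantorovich duality, $\tilde g(p)-\tilde g(q)=c(p-q)$ for $\mathbf p$-a.e.\ $(q,p)$. For a.e.\ such pair we also have $p\ne q$, $g(p)\ge\tilde g(p)$ and $g(q)\le\tilde g(q)$. Therefore $g(p)-g(q)\ge c(p-q)$, and the mean of $dg$ along $[q,p]$ is not in the interior of $\cK$. Jensen's inequality gives
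\[
\lambda m\le\int_0^1\!\!\int_\Omega\Psi(dg)\,\varrho_t\,dt\le\frac{\lambda m}2+\int_\Omega\big(\Psi(dg)-\lambda/2\big)_+ .\qedhere
\]
\end{proof}

\section{Mass estimate on purely unrectifiable sets}\label{s:mass}

Given a splitting, an {\em $(A,J)$-weight} is a nonnegative function $\chi\in C^{1,1}(V)$, supported in $D_{2J}$, such that
\[
\chi+|d\chi|+|d^2\chi|\le A\exp(-\|\cdot\|)\ \text{ on }V,\qquad \chi\ge A^{-1}\exp(-\|\cdot\|)\ \text{ on }D_{J/2}.
\]
We compare the mass of $\nu$ with that of $V$ through
\[
\Delta_\nu(\chi)=\int\chi\circ\Pi\,d\nu-\int_V\chi .
\]

\begin{Def}
A hyperplane $V$ is {\em stable} if it belongs to a splitting with the following property. For all $A\ge1$ and $\sigma>0$ there are $\eta\le\eta_*$, $J\ge10$ and $\gamma>0$ such that, for every $(\eta,J)$-flat $\nu\in\cT$ and every $(A,J)$-weight $\chi$,
\begin{equation}\label{e:stable}
\Delta_\nu(\chi)\ge-\sigma\gamma J^{-k},\qquad\text{and}\qquad\Delta_\nu(\chi)\ge\gamma\ \text{ if $\nu$ is tilted.}
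\end{equation}
\end{Def}

The following theorem is the only place where pure unrectifiability is used.

\begin{The}\label{t:nostable}
No hyperplane in $\cV$ is stable.
\end{The}

\begin{proof}
Suppose that $V\in\cV$ is stable. The constants $A=A(X,V)$ and $\sigma=\sigma(k)$ will be specified below. Take the corresponding $\eta,J,\gamma$ and put $\theta=1/(20J)$. Choose $r_j\to0$ with $\mu_j:=\mu_{x_0,r_j}\to\nu_V$, and set
\[
F^j=(F-x_0)/r_j,\qquad F_j=F^j\cap B(0,4),\qquad \ep_j=\mu_j(B(0,6)\sm F^j)+1/j .
\]
Then $\ep_j\to0$, $\sup_{F_j}|h|\to0$ and $\sup_{D_3}\dist(\cdot,F_j)\to0$.

\smallskip
{\em Step 1: the stopping scale.} For $x\in F_j$, with $\sup\emptyset=0$, let
\begin{align*}
a(x)&=\eta^{-1}\sup\{|h(y-x)|:\ y\in F_j,\ |h(y-x)|>\eta\|\Pi(y-x)\|\},\\
b(x)&=\sup\{r\le1:\ \mu_j(B(x,r)\sm F^j)>\sqrt{\ep_j}\,r^k\}.
\end{align*}
For a parameter $t_j\in(0,1/j)$ we define a $\theta$-Lipschitz function on $V$ by
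\[
\rho(p)=\max\Big\{t_j,\ \sup_{x\in F_j}\big(\max\{a(x),b(x)\}-\theta\|p-\Pi x\|\big)\Big\}.
\]
It tends to $0$ uniformly as $j\to\infty$, and
\begin{equation}\label{e:cone}
|h(y-x)|\le\eta\max\{\|\Pi(y-x)\|,\rho(\Pi x)\}\qquad\text{for }x,y\in F_j.
\end{equation}
Suppose that $x_j\in F_j\cap Z_3$, $s_j\to0$ and $s_j\ge\rho(\Pi x_j)/2$. By (T1), (T2) and the definition of $b$, along a subsequence
\begin{equation}\label{e:blow}
(\mu_j\res F_j)_{x_j,s_j}\to\nu\in\cT\qquad\text{and}\qquad(F_j-x_j)/s_j\to Y.
\end{equation}
It follows that, for large $j$ and every choice of $t_j$,
\begin{equation}\label{e:cover}
\dist(p,\Pi(F_j))\le\rho(p)\qquad\text{for all }p\in D_2.
\end{equation}
Otherwise we take $p_j$ whose distance $s_j>\rho(p_j)$ is attained at $x_j\in F_j$. Then $s_j\to0$ and $\rho(\Pi x_j)\le2s_j$. By \eqref{e:cone}, the limit \eqref{e:blow} contradicts \eqref{e:eta*}.

As $t_j$ decreases to $0$, the sets $D_2\cap\{\rho=t_j\}$ decrease, by \eqref{e:cover}, to a subset of $\Pi(\{a=0\})$. The set $\{a=0\}\subset F_j$ lies on a Lipschitz graph, so it is $\cH^k$-null by \eqref{e:standing}. We fix $t_j$ so that $\cH^k(D_2\cap\{\rho=t_j\})\le1/j$.

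\smallskip
{\em Step 2: a partition of unity.} Take a maximal disjoint family of discs $D(p_i,\rho_i/2)$ with $\rho_i=\rho(p_i)$. The discs $D(p_i,2\rho_i)$ cover $V$. Let $\psi\ge0$ be smooth and supported in $D_J$, with $\psi\ge C^{-1}\exp(-\|\cdot\|)$ on $D_{J-1}$ and with derivatives of order $0,1,2$ bounded by $C\exp(-\|\cdot\|)$. Here $C$ does not depend on $J$. Put
\[
\psi_i(p)=\psi\Big(\frac{p-p_i}{\rho_i}\Big),\qquad\chi_i=\frac{\psi_i}{\sum_l\psi_l}.
\]
On the support of $\psi_i$ we have $|\rho-\rho_i|\le\rho_i/20$. Hence $\sum_l\psi_l$ is bounded below, and its derivatives of order $m\le2$ are bounded by $C\rho^{-m}$, independently of $J$.

Let $\mathcal I=\{i:p_i\in D_1\}$, so that $\sum_{\mathcal I}\rho_i^k\le4^k$. For $i\in\mathcal I$ choose $y_i\in F_j$ with $\|\Pi y_i-p_i\|\le\rho_i$. Then $\chi_i(\Pi y_i+\rho_i\,\cdot)$ is an $(A,J)$-weight, with $A$ depending only on $X$ and $V$. By \eqref{e:cone}, every limit \eqref{e:blow} with centers $y_i$ and radii $\rho_i$ is $(\eta,J)$-flat. The weights form a compact class, so \eqref{e:stable} implies, for large $j$,
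\begin{equation}\label{e:all}
\Delta_{\mu_j\res F_j}(\chi_i)\ge-2\sigma\gamma J^{-k}\rho_i^k\qquad\text{for all }i\in\mathcal I.
\end{equation}
Let $\mathcal I'$ be the set of $i\in\mathcal I$ for which some $x\in F_j$ satisfies $\|\Pi x-p_i\|\le2\rho_i$ and $a(x)\ge\rho(\Pi x)/2$. For such an $x$ we have $\rho_i/4\le a(x)\le2\rho_i$. So there is $y\in F_j$ with $\|\Pi(y-x)\|\le2\rho_i$ and $|h(y-x)|\ge\eta\rho_i/8$. The corresponding limits are therefore tilted, and for large $j$
\begin{equation}\label{e:some}
\Delta_{\mu_j\res F_j}(\chi_i)\ge\gamma\rho_i^k/2\qquad\text{for all }i\in\mathcal I'.
\end{equation}

\smallskip
{\em Step 3: summation.} For $p\in D_{1/2}$ with $\rho(p)>t_j$, choose $x\in F_j$ such that $r=\max\{a(x),b(x)\}$ satisfies $r-\theta\|p-\Pi x\|\ge\rho(p)/2$. Then $p\in D(\Pi x,r/\theta)$ and $\rho(\Pi x)\le2r$. By the definition of $b$ and Vitali's covering lemma, the points $p$ for which $r=b(x)$ form a set of measure at most $C\theta^{-k}\sqrt{\ep_j}$.

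Thus, for large $j$, half of $D_{1/2}$ is covered by discs $D(\Pi x,a(x)/\theta)$ with $a(x)\ge\rho(\Pi x)/2$. We extract a disjoint subfamily whose fivefold enlargements cover the same set. Each of its discs contains a point $p_i$ with $i\in\mathcal I'$ and $\rho_i\ge a(x)/2$. Therefore
\[
\sum_{i\in\mathcal I'}\rho_i^k\ge\tfrac12(400J)^{-k}.
\]
For $\sigma=\sigma(k)$ small, \eqref{e:all} and \eqref{e:some} give
\[
\Delta_{\mu_j\res F_j}\Big(\sum_{i\in\mathcal I}\chi_i\Big)\ge\tfrac18\gamma(400J)^{-k}.
\]
But $\sum_{\mathcal I}\chi_i$ takes values in $[0,1]$, equals $1$ on $D_{1-o(1)}$ and vanishes outside $D_{1+o(1)}$. Since $\Pi_\#(\mu_j\res F_j)\to\nu_V$ near $D_2$, the left-hand side tends to $0$. This is a contradiction.
\end{proof}

\section{Existence of a stable tangent hyperplane}\label{s:stable}

\subsection{Ridges}

\begin{Pro}\label{p:ridge}
Every ridge $V$ is stable.
\end{Pro}

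\begin{proof}
Take a splitting $(V,h,e)$. For $v\in V$, let $[\alpha(v)-\beta(v),\alpha(v)+\beta(v)]$ be the set of values at $e$ of the subgradients of the norm at $v$. The functions $\alpha,\beta$ are bounded and $0$-homogeneous, and $\alpha$ is odd. Call $v$ {\em regular} if the restriction of the norm to $V$ is differentiable at $v$. Almost every $v$ is regular, and then
\begin{equation}\label{e:sub}
\|v+u+te\|\ge\|v\|+\ell(v)(u)+\alpha(v)t+\beta(v)|t|\qquad\text{for }u\in V,\ t\in\R.
\end{equation}
Put $\omega(v)=-\ph'(\|v\|)$ and $\kappa=\omega\beta$, and write $f_r=r^{-k}f(\cdot/r)$. Since $V$ is a ridge, $\int_V\kappa>0$. Replacing $e$ by $e+w$, with $w\in V$, adds $-\int_V\partial_wK(v)\,v\,dv=w$ to the vector $\int_V\omega\alpha\,v\,dv$. We choose $e$ so that this vector vanishes.

Fix $A$, and let $R=5+\|\Pi\|$ and $J=2R+10$. Consider any sequence of $(\eta,J)$-flat measures $\nu$ and of $(A,J)$-weights $\chi$ with $\eta\to0$; we omit the index. We prove that $\liminf\Delta_\nu(\chi)/\eta\ge0$, and that $\liminf\Delta_\nu(\chi)/\eta\ge c_0$ if the measures are tilted, with $c_0>0$ independent of the sequence. Then \eqref{e:stable} holds with $\gamma=c_0\eta/2$ for small $\eta$.

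We have $|h|\le C\eta$ on $Y\cap Z_{5J}$, and $m=\Pi_\#\nu\to\nu_V$ by Lemma~\ref{l:flat}. Approximation by continuous functions shows that, for compactly supported $f\in L^1(V)$,
\begin{equation}\label{e:L1}
\int f(q-p)\,dm(q)\to\int_Vf\qquad\text{in }L^1_{\rm loc}(dp).
\end{equation}
By \eqref{e:dense} there is a Borel map $x:D_{3J}\to Y$ with $\|\Pi x(p)-p\|\le C\eta$. Let $H(p)=h(x(p))$. For a fixed $r\in(0,1]$ we set
\[
\Lambda_r=\frac1r\iint\chi(p)\,\kappa_r(\Pi y-p)\,|h(y)-H(p)|\,d\nu(y)\,dp\ \ge0.
\]
The constants $C$ below do not depend on $r$, while the terms $o(\eta)$ may.

\smallskip
{\em Step 1: $\Delta_\nu(\chi)\ge\Lambda_r-Cr\eta-o(\eta)$.} By \eqref{e:max},
\begin{equation}\label{e:Km}
K_s*m(p)-1=\int\big[K_s(\Pi y-p)-K_s(y-x(p))\big]\,d\nu(y).
\end{equation}
Hence $|K_s*m-1|\le C\eta/s$ on $D_{3J}$ for $\eta\le s\le1$. Also $|\chi-K_s*\chi|\le Cs^2$, because $K$ is even. For $\eta\le s\le1/2$ we obtain
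\begin{multline*}
|\Delta_\nu(K_s*\chi-K_{2s}*\chi)|\\
=\Big|\int_V(\chi-K_{2s}*\chi)(K_s*m-1)-\int_V(\chi-K_s*\chi)(K_{2s}*m-1)\Big|\le Cs\eta .
\end{multline*}
Summing over $s=r/2,r/4,\dots$ down to the scale $\eta$, where the remainder is $O(\eta^2)$, gives
\[
|\Delta_\nu(\chi)-\Delta_\nu(K_r*\chi)|\le Cr\eta.
\]
Next we insert \eqref{e:sub} into \eqref{e:Km}, with $v=\Pi y-p$, $u=p-\Pi x(p)$ and $t=h(y)-H(p)$. By Taylor's formula for $\ph$, for a.e.\ $p$,
\[
K_r*m(p)-1\ge\frac1r\int\omega_r(v)\big[\ell(v)(u)+\alpha(v)t+\beta(v)|t|\big]\,d\nu(y)-o(\eta).
\]
We integrate against $\chi(p)\,dp$. The last term gives $\Lambda_r$. The terms containing $u$ and $H(p)$ are $o(\eta)$ by \eqref{e:L1}, since $\omega\ell$ and $\omega\alpha$ are odd. The remaining term is
\[
\frac1r\int h(y)\int_V\chi(\Pi y-v)\,\omega_r(v)\alpha(v)\,dv\,d\nu(y).
\]
It is at most $Cr\eta$ in absolute value, because $\omega\alpha$ has zero integral and zero first moments. This proves Step~1, and letting $r\to0$ proves the first claim.

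\smallskip
{\em Step 2: $\int_{Z_R}|h-\bar H|\,d\nu\le C\Lambda_r+o(\eta)$, where $\bar H$ is the mean of $H$ on $D_{R+1}$.} Fix $c\in(0,1)$ such that $\int_V\min\{\kappa,\kappa(\cdot-z)\}\ge c$ for $z\in D_c$. For $z\in D_{cr}$, we integrate
\[
|H(p+z)-H(p)|\le|h(y)-H(p+z)|+|h(y)-H(p)|
\]
against $\min\{\kappa_r(\Pi y-p),\kappa_r(\Pi y-p-z)\}\,d\nu(y)\,dp$. Using \eqref{e:L1}, the bound $|H|\le C\eta$ and the lower bound for $\chi$ on $D_{R+2}$, we find
\[
r^{-k}\int_{D_{cr}}\int_{D_{R+1}}|H(p+z)-H(p)|\,dp\,dz\le Cr\Lambda_r+o(\eta).
\]
Joining pairs of points of $D_{R+1}$ by $\lceil 2(R+1)/(cr)\rceil$ equal steps, we deduce that $\int_{D_{R+1}}|H-\bar H|\le C\Lambda_r+o(\eta)$. To conclude, we integrate $|h(y)-\bar H|\le|h(y)-H(p)|+|H(p)-\bar H|$ against $\kappa_r(\Pi y-p)\,d\nu(y)\,dp$ and use \eqref{e:L1} again.

\smallskip
{\em Step 3: for tilted measures and small $\eta$, $\int_{Z_R}|h-\bar H|\,d\nu\ge c_1\eta$.} If there is no such $c_1>0$, the integral is $o(\eta)$ along some sequence of tilted measures. There is $x\in Y\cap Z_5$ such that $t=\bar H-h(x)$ satisfies $\eta/16\le|t|\le C\eta$. We apply \eqref{e:max} at $x+te$ and at $x$, and replace $h(y)$ by $\bar H$. With $v=\Pi(y-x)$, this gives
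\begin{equation}\label{e:spike}
\int\big[K(v)-K(v+te)\big]\,d\nu(y)\le o(\eta).
\end{equation}
Let $\vartheta(v)$ be the oscillation of $\ell(\cdot)|_V$ on $D(v,\eta)$. It is bounded, and it tends to $0$ when $\eta\to0$ and $v$ tends to a regular point. So its integral against $\nu$ over bounded sets tends to $0$. For regular $v'\in D(v,\eta)$, inequality \eqref{e:sub} at $v'$ and convexity at $v$ give
\[
\|v+te\|\ge\|v\|+\alpha(v')t+\beta(v')|t|-C\eta\,\vartheta(v).
\]
Averaging in $v'$, we see that the left-hand side of \eqref{e:spike} is at least
\[
\int_V\big(\omega\alpha\,t+\kappa|t|\big)\tilde m-o(\eta),\qquad\text{where }\ \tilde m(v')=\eta^{-k}m(D(\Pi x+v',\eta)).
\]
On $D_1$ the functions $\tilde m$ are uniformly bounded, by (T3) and $|h|\le C\eta$, and they converge weakly$^*$ to $1$. The last integral is therefore $|t|\int_V\kappa+o(\eta)$, which contradicts \eqref{e:spike}.

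The three steps, with $r\to0$, prove the second claim.
\end{proof}

\subsection{Stationarity of the tangent measures}
By Theorem~\ref{t:nostable} and Proposition~\ref{p:ridge}, {\em $\cV$ contains no ridge}. In particular, Lemma~\ref{l:P} applies to every $T\in\cV$, and $P_T$ is continuous on $\cV$.

\begin{Lem}\label{l:ties}
If $\nu\in\cT$, then $y-x\notin\Sigma$ for $\nu\otimes\nu$-a.e.\ $(x,y)$.
\end{Lem}

\begin{proof}
Otherwise there is a $C^1$ hypersurface $S$ such that the pairs with $y-x\in S\cap\Sigma$ have positive measure. For almost every such pair, $x$ is a $\nu$-density point of $y-S$. The limits of $\nu_{x,r}$ are then concentrated on the tangent hyperplane $T_{y-x}S$. By Lemma~\ref{l:flat}, $\nu_{x,r}\to\nu_T$ with $T=T_{y-x}S$. Thus $T$ belongs to $\cV$ and depends only on $x$. Fixing a suitable $x$, we find a set $Q\subset S\cap\Sigma$ with $\cH^k(Q)>0$ and $T_zS=T$ for all $z\in Q$.

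The map $(t,z)\mapsto tz$ sends $(0,\infty)\times Q$ into $\Sigma$, which is Lebesgue null. By the area formula its Jacobian vanishes a.e., that is, $z\in T_zS=T$ for a.e.\ $z\in Q$. So $T$ is a ridge, a contradiction.
\end{proof}

In the next proof, the passage from a divergence constraint to invariance of the blow-ups is the one used for anisotropic varifolds in \cite{DDG}. The average over scales is borrowed from the theory of the scenery flow, see \cite{Hoc}.

\begin{Pro}\label{p:W}
For every $\nu\in\cT$ there is a Radon measure $W$ on $X\times\cV$, with first marginal $\nu$, that has the following properties. In particular $\cV\ne\emptyset$.
\begin{enumerate}[label=(W\arabic*)]
\item $\int d\psi(x)(P_Tw)\,dW(x,T)=0$ for all $\psi\in C^1_c(X)$ and $w\in X$.
\item For $W$-a.e.\ $(x,T)$, if $\nu_{x,r}$ converges as $r\to0$, then its limit is $\nu_T$.
\item For every splitting such that $\Pi$ is proper on $Y$, and every nonnegative $\chi\in C_c(V)$,
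\[
\int_{\Pi(Y)}\chi\le\int\chi(\Pi x)\,|\xi_T(e)|\,dW(x,T),
\]
where $\xi_T$ is a unit normal of $T$.
\end{enumerate}
\end{Pro}

\begin{proof}
{\em Step 1: a conservation law.} By Lemma~\ref{l:ties}, the function in \eqref{e:max} can be differentiated under the integral sign at $\nu$-a.e.\ $x$. Such an $x$ is a maximum point, so $\int dK_r(y-x)\,d\nu(y)=0$. Since $dK_r$ is odd,
\[
\iint dK_r(y-x)(w)\,\big(\psi(y)-\psi(x)\big)\,d\nu(y)\,d\nu(x)=0.
\]
Expanding $\psi$ to first order, we obtain
\begin{equation}\label{e:flux}
\lim_{r\to0}\int d\psi(x)\big(M(\nu_{x,r})w\big)\,d\nu(x)=0.
\end{equation}
The map $M$ is bounded on $\cT$, and $\tr M=-\int t\ph'(t)\,d(t^k)=k$ on $\cT$.

\smallskip
{\em Step 2: gain of invariance.} Let $\cT_l$ be the closed set of measures in $\cT$ that are invariant under the translations of some $l$-dimensional subspace. By Lemma~\ref{l:flat}, $\cT_k=\{\nu_T:T\in\cV\}$. We claim that, if $l<k$ and $\nu\in\cT_l$, then
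\begin{equation}\label{e:gain}
\lim_{r\to0}\dist(\nu_{x,r},\cT_{l+1})=0\qquad\text{for }\nu\text{-a.e.\ }x.
\end{equation}
Let $\nu$ be invariant along $L$, with $\dim L=l$, and let $\bar M$ be a weak$^*$ limit point in $L^\infty(\nu)$ of $x\mapsto M(\nu_{x,r})$. Integration by parts shows that $\bar M(x)$ is the identity on $L$. Its trace is $k\ne l$, so its range strictly contains $L$. By \eqref{e:flux}, $\int d\psi(\bar Mw)\,d\nu=0$ for all $\psi$ and $w$. Blowing up this identity at a Lebesgue point $x$ of $\bar M$, we see that all limits of $\nu_{x,r}$ are invariant along the range of $\bar M(x)$. This proves \eqref{e:gain}.

\smallskip
{\em Step 3: averaging over scales.} Fix $\nu\in\cT$. Let $W$ be a limit point of the measures on $X\times\cT$ given by
\[
W_N=\frac1N\sum_{i=1}^N\int\delta_{(x,\nu_{x,2^{-i}})}\,d\nu(x).
\]
For a nonnegative $\psi\in C_c(X)$, let $\mathbf P$ be the second marginal of $\psi W$. Define an operator on $C(\cT)$ by
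\[
Sf(\nu')=\int_{B(0,1)}f(\nu'_{y,1/2})\,d\nu'(y).
\]
By Fubini's theorem and (T3),
\[
\int\psi(x)\,Sf(\nu_{x,r})\,d\nu(x)-\int\psi(y)\,f(\nu_{y,r/2})\,d\nu(y)\to0\qquad\text{as }r\to0.
\]
Hence $\mathbf P$ is $S$-invariant. The same computation shows that $S^if(\nu')$ is the integral of $f(\nu'_{y,2^{-i}})$ against a probability measure bounded by $\nu'\res B(0,2)$. Suppose that $\mathbf P$ is concentrated on $\cT_l$ with $l<k$, and let $f=\dist(\cdot,\cT_{l+1})$. By \eqref{e:gain},
\[
\int f\,d\mathbf P=\int S^if\,d\mathbf P\to0\qquad\text{as }i\to\infty.
\]
By induction, $W$ is concentrated on $X\times\cT_k$, which we identify with $X\times\cV$.

Property (W1) follows from \eqref{e:flux} and Lemma~\ref{l:P}. Property (W2) holds because all the $W_N$ have first marginal $\nu$, so their convergence persists when $x$ is restricted to a Borel set.

For (W3), let $\mathbf s$ be the image of $\cH^k\res\Pi(Y)$ under a Borel right inverse of $\Pi|_Y$. The function $f(\nu')=\cH^k(\Pi(B(0,1)\cap\operatorname{supp}\nu'))$ is upper semicontinuous on $\cT$, and $f(\nu_T)=|\xi_T(e)|$ by \eqref{e:jac}. We have $\mathbf s(B(x,r))\le r^kf(\nu_{x,r})$ for $x\in Y$. By Fubini's theorem and (T3),
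\[
\int_{\Pi(Y)}\chi=\lim_{r\to0}\int\chi(\Pi x)\,\frac{\mathbf s(B(x,r))}{r^k}\,d\nu(x)\le\int\chi(\Pi x)\,f(\nu_T)\,dW(x,T).\qedhere
\]
\end{proof}

\subsection{An extremal hyperplane}
Let $\mathcal N$ be the compact set of unit normals of the hyperplanes in $\cV$. We choose $h\in\mathcal N$ of maximal Euclidean length and put $V=\ker h$. Let $e_0=n(h)$, and define $e_1\in X$ by $\xi(e_1)=\langle\xi,h\rangle/|h|^2$. For $\xi\in\mathcal N$ we have $|\xi(e_0)|\le1$ by \eqref{e:n}, and $1-\xi(e_1)\ge|\xi-h|^2/(2|h|^2)$ by maximality.

Let $C_0=\max\{|\xi(w)|:\xi\in\mathcal N,\ \|w\|\le1\}$. We complete the splitting with $e=(1-s)e_0+se_1$, where $s\in(0,1/2]$ is so small that
\begin{equation}\label{e:close}
C_0\|e-e_0\|\le1/4.
\end{equation}
For $T\in\cV$, with unit normal $\xi$ oriented so that $\xi(e)\ge0$, we set
\[
\tau(T)=1-\xi(e),\qquad\tau_0(T)=1-|\xi(e_0)|.
\]
There is $c>0$ such that
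\begin{equation}\label{e:tau}
\tau(T)\ge c\big(1-\xi(e_0)+|\xi-h|^2\big)\ge c\,\tau_0(T).
\end{equation}
Thus $\tau$ vanishes only at $V$, whereas $\tau_0$ may vanish on a larger set. For $W$ as in Proposition~\ref{p:W}, we denote by $G$ the first marginal of $\tau W$.

\begin{Lem}\label{l:comp}
Let $\nu\in\cT$, $x\in Y$ and $r>0$, and let $W$ be a measure on $X\times\cV$ with first marginal $\nu$ that satisfies {\rm(W1)}. The constants below do not depend on these data.
\begin{enumerate}[label=(\alph*)]
\item For every $\ep>0$ there is $\delta(\ep)>0$ such that $G(B(x,2r))\le\delta(\ep)r^k$ implies $|h(y-x)|\le\ep r$ for all $y\in Y\cap B(x,r)$.
\item There are $L,\delta_0>0$ such that, if $\|p-\Pi x\|=\dist(p,\Pi(Y))=r$ for some $p\in V$, then
\[
W\big(B(x,Lr)\times\{\tau_0\ge\delta_0\}\big)\ge\delta_0r^k.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
The pairs $(\nu,W)$ form a compact class that is invariant under rescaling. So we take $x=0$ and $r=1$, and argue by contradiction.

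In (a) we obtain a limit pair with $T=V$ for $W$-a.e.\ $(y,T)$ with $\|y\|<2$. By (W1), the derivatives of $\nu$ along $V$ vanish in this ball. Lemma~\ref{l:flat} gives the contradiction.

In (b) we take $L=3+C_0\|e_0\|$. We obtain a limit pair and a unit vector $p\in V$ such that $\dist(p,\Pi(Y))\ge1$ and $\tau_0(T)=0$ for $W$-a.e.\ $(y,T)$ with $\|y\|<L$. If $\xi\in\mathcal N$ and $\xi(e_0)=1$, then $e_0$ is a subgradient of $\cA$ at $\xi$, so $n(\xi)=e_0$. Hence, when $\tau_0(T)=0$, the vector $P_Tp$ lies in the segment
\[
I=\{p+te_0:|t|\le C_0\}.
\]
Let $d$ be the Euclidean distance from the convex cone generated by $I$. It is nonincreasing in every direction of $I$. Let $q$ be a linear function equal to $1$ on $I$. Let $f\ge0$ be smooth and nonincreasing, with $f=1$ near $0$ and $f=0$ on $[\ep,\infty)$, for a small $\ep>0$. We test (W1) with $w=p$ and $\psi=f(d)g(q)$, where $g\ge0$ belongs to $C^1_c((-\infty,1+\ep))$. This gives
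\[
\int f(d)\,g'(q)\,d\nu\le0.
\]
So $q_\#(f(d)\nu)$ has a nondecreasing density on $(-\infty,1+\ep)$. It charges every neighborhood of $0$, hence every neighborhood of $1$. Letting $\ep\to0$, we find a point $y\in Y\cap I$. Since $\Pi e_0=e_0-e$, inequality \eqref{e:close} gives $\|\Pi y-p\|\le1/4$, a contradiction.
\end{proof}

Part (b) bounds the holes in $\Pi(Y)$ by a constant multiple of $G$. We need this constant to be small.

\begin{Pro}\label{p:holes}
For every $\ep>0$ there is $\eta>0$ with the following property. Let $\nu\in\cT$, and let $W$ be given by Proposition~\ref{p:W}. If $|h|\le\eta$ on $Y\cap Z_{10}$ and $\dist(\cdot,\Pi(Y))\le\eta$ on $D_5$, then
\[
\cH^k(D_1\sm\Pi(Y))\le\ep\,G(Z_{10}).
\]
\end{Pro}

\begin{proof}
We write $\mathcal G=G(Z_{10})$. The constants $C$ depend only on $X$, $\cT$ and the splitting.

\smallskip
{\em Step 1: holes.} Every $p\in D_5\sm\Pi(Y)$ determines a ball as in Lemma~\ref{l:comp}(b), with $r\le\eta$. For small $\eta$, Vitali's covering lemma and \eqref{e:tau} give
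\begin{equation}\label{e:holes}
\cH^k(D_1\sm\Pi(Y))\le C\,W(Z_2\times\{\tau_0\ge\delta_0\}),\qquad\cH^k(D_5\sm\Pi(Y))\le C\mathcal G.
\end{equation}

{\em Step 2: Lipschitz approximation.} Let $\ep_1=1/(2\|e\|)$ and $r_1=1/\|\Pi\|$. Let $Y_*$ be the set of $x\in Y\cap Z_5$ such that $G(B(x,2r))\le\delta(\ep_1)r^k$ for all $r\le r_1$. By Vitali's lemma, $\nu(Z_5\sm Y_*)\le C\mathcal G$.

For $x,y\in Y_*$ we have $|h(y-x)|\le\ep_1\|y-x\|$. This follows from Lemma~\ref{l:comp}(a) if $\|y-x\|\le r_1$, and from $|h|\le\eta$ otherwise. Hence $h=g\circ\Pi$ on $Y_*$, for a $C$-Lipschitz function $g:D_5\to[-\eta,\eta]$. By \eqref{e:holes},
\[
\cH^k(D_5\sm\Pi(Y_*))\le C\mathcal G.
\]
For $\zeta\in V^*$ put $\xi_\zeta=h-\zeta\circ\Pi$. Rademacher's theorem, Lemma~\ref{l:flat} and (W2) show that
\begin{equation}\label{e:graph}
T=\ker\xi_{dg(\Pi x)}\qquad\text{for }W\text{-a.e.\ }(x,T)\in Y_*\times\cV.
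\end{equation}
We introduce the convex function
\[
\Phi(\zeta)=\cA(\xi_\zeta)-\xi_\zeta(e_0)+|\zeta|^2 .
\]
It satisfies $\Phi(\zeta)\ge|\zeta|^2$ by \eqref{e:n}, and $\Phi(\zeta)=o(|\zeta|)$ as $\zeta\to0$, because $e_0$ is the gradient of $\cA$ at $h$. If $|\zeta|\le C$ and $\ker\xi_\zeta\in\cV$, then $\Phi(\zeta)\le C\tau(\ker\xi_\zeta)$ by \eqref{e:tau}. Consequently
\begin{equation}\label{e:energy}
\int_{D_5}\Phi(dg)\le C\mathcal G.
\end{equation}

{\em Step 3: truncation.} For $\lambda>0$ let $\cK_\lambda=\{\Phi\le\lambda\}$, and let $l(\lambda)$ be the Lipschitz constant of $\Phi$ on $\{|\zeta|\le2\sqrt\lambda\}$. Then $l(\lambda)\to0$ as $\lambda\to0$. The convex function
\[
\Psi_\lambda(\zeta)=\inf_{\zeta'}\big(\Phi(\zeta')+l(\lambda)|\zeta-\zeta'|\big)
\]
equals $\Phi$ on $\cK_\lambda$, so it is at least $\lambda$ outside the interior of $\cK_\lambda$. Moreover $\Psi_\lambda(\zeta)\le\min\{\Phi(\zeta),l(\lambda)|\zeta|\}$.

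Fix a large integer $N$. We choose $1/N=\lambda_1>\dots>\lambda_N$ such that
\[
l(\lambda_{i+1})\le2^{-i}\min\{|\zeta|:\Phi(\zeta)\ge\lambda_i/2\}.
\]
Then
\[
\sum_{i=1}^N\big(\Psi_{\lambda_i}(\zeta)-\lambda_i/2\big)_+\le2\Phi(\zeta).
\]
Indeed, the terms vanish up to the first index with $\Phi(\zeta)\ge\lambda_i/2$. That term is at most $\Phi(\zeta)$, and each later one is at most $2^{1-i}|\zeta|^2$. By \eqref{e:energy} and Lemma~\ref{l:trunc}, there are $\lambda\in\{\lambda_1,\dots,\lambda_N\}$ and a function $\tilde g$ on $D_5$ such that
\[
\Phi(d\tilde g)\le\lambda\ \text{ a.e.},\qquad\cH^k(\{g\ne\tilde g\})\le\frac{C\mathcal G}{N\lambda}.
\]
We may assume $|\tilde g|\le\eta$. Let $Y_{**}=\{x\in Y_*:g(\Pi x)=\tilde g(\Pi x)\}$ and $\mathcal B=Z_5\sm Y_{**}$. Then
\begin{equation}\label{e:B}
\nu(\mathcal B)\le\frac{C\mathcal G}{N\lambda}.
\end{equation}

{\em Step 4: first variation.} Take a smooth $\chi_0:V\to[0,1]$, equal to $1$ on $D_2$ and supported in $D_3$. We test (W1) with $w=e_0$ and
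\[
\psi=(\chi_0\circ\Pi)\,(h-\hat g\circ\Pi),
\]
where $\hat g$ is a mollification of $\tilde g$. This is allowed because $Y\cap Z_3$ is bounded. By convexity, $\zeta=d\hat g(\Pi x)$ belongs to $\cK_\lambda$, and for large $N$ we have $\xi_\zeta(e_0)\ge1/2$. If $\xi$ is a unit normal of $T$, then \eqref{e:n} gives
\[
\xi_\zeta(P_Te_0)=\xi_\zeta(e_0)-\xi(e_0)\,\xi_\zeta(n(\xi))\ge\xi_\zeta(e_0)-|\xi(e_0)|\cA(\xi_\zeta)\ge\tfrac12\tau_0(T)-\lambda .
\]
Therefore, on $Y\cap Z_5$,
\[
d\psi(x)(P_Te_0)\ge\tfrac12\chi_0(\Pi x)\,\tau_0(T)-\lambda-C\eta .
\]
On $Y_{**}$ the left-hand side tends to zero, boundedly and $W$-a.e., as the mollification parameter tends to zero. This follows from \eqref{e:graph}, because $d\tilde g=dg$ a.e.\ on $\{g=\tilde g\}$ and $P_Te_0\in T$. Thus (W1) and \eqref{e:B} give
\[
\int_{(\mathcal B\cap Z_2)\times\cV}\tau_0\,dW\le C(\lambda+\eta)\,\nu(\mathcal B)\le\frac CN\Big(1+\frac\eta{\lambda_N}\Big)\mathcal G .
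\]
On $Y_{**}$ we have $|dg(\Pi x)|^2\le1/N$ a.e., so $\tau_0<\delta_0$ there for large $N$, again by \eqref{e:graph}. We conclude from the first inequality in \eqref{e:holes}, taking $N$ large and then $\eta\le\lambda_N$.
\end{proof}

\begin{Pro}\label{p:stable}
The hyperplane $V$ is stable.
\end{Pro}

\begin{proof}
Fix $A$ and $\sigma$, and let $\ep>0$. Let $\nu$ be $(\eta,J)$-flat and let $\chi$ be an $(A,J)$-weight. By (W3),
\[
\Delta_\nu(\chi)\ge\int\chi\circ\Pi\,dG-\int_{V\sm\Pi(Y)}\chi .
\]
Choose points $x_l\in Y\cap Z_{3J}$ whose projections form a maximal $1/2$-separated subset of $\Pi(Y)\cap D_{3J}$. Let $\eta$ be small in terms of $\ep$, independently of $J$. By \eqref{e:dense}, the discs $D(\Pi x_l,1)$ cover $D_{2J}$, and Proposition~\ref{p:holes} applies after a translation by $x_l$. Hence
\begin{align*}
\int_{V\sm\Pi(Y)}\chi&\le CA\ep\sum_l\exp(-\|\Pi x_l\|)\,G(Z(\Pi x_l,10))\\
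&\le CA\ep\int\exp(-\|\Pi x\|)\,dG(x)\\
&\le CA^2\ep\int\chi\circ\Pi\,dG+CA\ep\exp(-J/4).
\end{align*}
In the last line we used the lower bound for $\chi$ on $D_{J/2}$, and $G(Z_r)\le\nu(Z_r)\le Cr^k$ for $r\ge1$. We fix $\ep$ small in terms of $A$, and the corresponding $\eta$. Then
\[
\Delta_\nu(\chi)\ge\tfrac12\int\chi\circ\Pi\,dG-\exp(-J/4).
\]
If $\nu$ is tilted, there are $x,y\in Y\cap Z_5$ with $|h(y-x)|\ge\eta/8$ and $\|y-x\|\le r_2:=10+10\|e\|$. Lemma~\ref{l:comp}(a) bounds $G(B(x,2r_2))$ from below in terms of $\eta$. So there is $\gamma=\gamma(A,\eta)>0$ such that $\int\chi\circ\Pi\,dG\ge4\gamma$ for all large $J$. It remains to take $J$ so large that $\exp(-J/4)\le\gamma\min\{1,\sigma J^{-k}\}$.
\end{proof}

\section{Proof of the main results}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The implication (i) $\Rightarrow$ (ii) is Kirchheim's theorem \cite[Theorem 9]{Kir}.

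We prove (ii) $\Rightarrow$ (iii). Let $E'\subset E$ be a Borel set and let $\ep>0$. By (ii) and Vitali's theorem, almost all of $E'$ is covered by disjoint balls $B(x,r)$ with $r<\ep$ and $r^k\le(1+\ep)\cH^k(E'\cap B(x,r))$. The measures $\cH^k\le\cS^k$ have the same null sets, so $\cS^k(E')=\cH^k(E')$. This gives (iii).

We prove (iii) $\Rightarrow$ (i). If $E$ is not $k$-rectifiable, its purely $k$-unrectifiable part has positive measure, and it satisfies (iii) by the Lebesgue density theorem. So we may assume \eqref{e:standing}. Propositions~\ref{p:W} and~\ref{p:stable} then provide a stable hyperplane in $\cV$, contrary to Theorem~\ref{t:nostable}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:groups}]
One implication is again Kirchheim's theorem. For the other, recall that $\|\cdot\|$ restricts to a norm on $H^1$ for which $\pi$ is $1$-Lipschitz \cite[Section 2]{JM}. By \cite[2.10.18(3)]{Fed} and Egorov's theorem, $E$ is exhausted in measure by compact sets $F$ such that
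\[
\cH^k(E\cap B(x,r))=(1+o(1))r^k,\qquad\cH^k(E\cap S)\le(1+o(1))(\diam S/2)^k,
\]
uniformly for $x\in F$ and for closed sets $S$ meeting $F$, as $r$ and $\diam S$ tend to $0$.

Fix $\ep>0$. By \eqref{e:box} and compactness, there is $\delta\in(0,1/4)$ such that $\|w^{-1}z\|\le2-5\delta$ whenever $\|w\|,\|z\|\le1$ and $\|\pi w\|\le1-\ep$. Suppose that $x,y\in F$ are at distance $r$ and that $\|\pi x-\pi y\|\le(1-\ep)r$. The balls $B(x,(1-2\delta)r)$ and $B(y,\delta r)$ are disjoint, and their union has diameter at most $2(1-2\delta)r$. Hence
\[
(1-2\delta)^k+\delta^k\le(1+o(1))(1-2\delta)^k,
\]
which is false for small $r$.

Thus $\pi$ is bi-Lipschitz on small pieces $F'$ of $F$, with constant tending to $1$ at small distances. It preserves $\cH^k$ on such a piece and maps balls into balls of the same radius. So $\pi(F')$ has lower density at least one almost everywhere, and its upper density is at most one almost everywhere by \cite[2.10.18(3)]{Fed}. By Theorem~\ref{t:main}, $\pi(F')$ is $k$-rectifiable, and therefore so is $F'$.
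\end{proof}

\end{document}
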